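\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\Sy}{\mathcal S}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\Or}{\mathcal O}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\Hf}{\mathfrak H}
\newcommand{\LL}{\mathbb L}
\newcommand{\sD}{\mathsf D}
\newcommand{\sI}{\mathsf I}
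\newcommand{\Pb}{P_{\rm r}}
\newcommand{\Sr}{\Sigma_{\rm r}}
\newcommand{\Ran}{\operatorname{Ran}}

\begin{document}

\title{Space-Adiabatic Perturbation Theory\\ for Interacting Electrons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider infinitely many interacting fermions on $\Z^d$ in electromagnetic potentials of order one which vary on the scale $1/\eps$ in space and time. The unperturbed crystal is assumed to have a gapped ground state and an isolated quasi-particle band with non-vanishing spectral weight. The interaction has finite range and arbitrary strength, the band may be topologically non-trivial, and the potentials may close the gap. We prove that an added electron is governed, to all orders in $\eps$ and for all polynomially long times, by a one-particle Hamiltonian whose leading term is the Peierls substitution. For a simple band its charge follows the semiclassical equations of solid state physics, including anomalous velocity and orbital magnetic moment, with an error of order $\eps^2$. Berry curvature and magnetic moment are identified as derivatives of many-body form factors. As an example we verify the hypotheses for weakly interacting band insulators.
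\end{abstract}

\section{Introduction}

An electron added to an insulator polarizes the filled bands and interacts with the electrons in them. Solid state physics nevertheless treats it as a single particle. All it retains of the crystal is a dispersion relation $E$, a Berry curvature $\F$ and a magnetic moment $\M$. In slowly varying electric and magnetic fields $\E$, $B$ its position $r$ and kinetic momentum $\kappa$ are supposed to obey the semiclassical model
\begin{equation}\label{sc}
\begin{gathered}
\dot r_i=\partial_{\kappa_i}H_{\rm sc}-\eps\,\F_{il}(\kappa)\,\dot\kappa_l\,,\qquad
\dot\kappa_i=\E_i(t,r)+B_{il}(t,r)\,\dot r_l-\partial_{r_i}H_{\rm sc}\,,\\
H_{\rm sc}=E(\kappa)-\tfrac\eps2\,B_{il}(t,r)\,\M_{il}(\kappa)\,.
\end{gathered}
\end{equation}
Here $\eps\ll1$ is the ratio of the lattice spacing to the scale of the fields, and repeated vector indices are summed.

Space-adiabatic perturbation theory \cite{PST} provides a derivation of (\ref{sc}) from a \emph{one-particle} Schr\"odinger operator \cite{PST2}. This takes for granted that the other electrons can be forgotten. Our aim is to start instead from the many-body equation
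\begin{equation}\label{MB}
i\eps\,\partial_t\Psi=H^\eps(t)\Psi\,,\qquad
H^\eps(t)=\sum_{x\in\Z^d}\big(\h_x^{A}+\phi(t,\eps x)\,\n_x\big)\,,
\end{equation}
where $\n_x$ is the density and $\h_x^A$ is an arbitrary finite-range energy density, minimally coupled to the vector potential $A(t,\eps x)$. The difficulty is that the potentials act on all the electrons. Their effect is not small in any Hilbert space norm, and in general $H^\eps(t)$ has no gap, so there is no spectral subspace to be followed. The derivation has four parts.

\medskip\noindent{\bf (i) Dressed vacuum.} We construct a state $\varpi_t$ which looks locally like a gauge transform of the unperturbed ground state and solves (\ref{MB}) up to $\Or(\eps^\infty)$ on local observables (Theorem~\ref{Tvac}).

\medskip\noindent{\bf (ii) Reference space.} We construct almost local operators $c(f)$ which add a dressed electron with wave function $f\in\ell^2(\Z^d,\C^M)$ to $\varpi_t$ (Theorem~\ref{Tc}). They take the place of the intertwining unitary of the one-particle theory.

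\medskip\noindent{\bf (iii) Effective Hamiltonian.} The many-body evolution of such a state is given by $i\eps\partial_tf=\widehat hf$ up to $\Or(\eps^\infty)$, uniformly in $f$ and for all times polynomial in $1/\eps$. Here $\widehat h$ is a semiclassical operator whose principal symbol is $E(k-A)+\phi$ in the case of a simple band. Several electrons evolve independently as long as they stay apart (Theorem~\ref{Tdyn}).

\medskip\noindent{\bf (iv) Semiclassical limit.} For a simple band the excess charge is transported by (\ref{sc}) up to $\Or(\eps^2)$ (Theorem~\ref{Tsc}). The initial state is any exact state of the unperturbed band, and the coefficients $E,\F,\M$ are defined through correlation functions of the unperturbed crystal. Thus none of our auxiliary constructions enters this statement.

\medskip
Let us describe what was known. For independent electrons (\ref{sc}) is due to Niu and coworkers \cite{SN}. It was proved in \cite{PST2}, building on \cite{NS,PST}; see \cite{ST,FT} for extensions. The question whether a one-particle description survives the interaction goes back to Kohn \cite{Kohn}. Berry curvature and dipole moments of interacting quasi-particles have been obtained by formal Green function and diagrammatic methods \cite{SB,CS}. There are rigorous results for a single particle coupled to a Bose field \cite{TS,BCFFS}, where the external potential does not act on the vacuum.

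For extended gapped systems the adiabatic theorem was proved in \cite{BDF,MT}. It was extended to slowly varying scalar potentials which close the gap by Teufel \cite{T}, and to infinite systems with a gap only in the bulk in \cite{HT}. These works concern the ground state. Part (i) follows their scheme, the additional ingredient being a vector potential of order one. Quasi-particles above a gapped vacuum have been studied without external fields \cite{Y,Hae,BDN}. We know of no earlier proof of (ii)--(iv) in the presence of interactions at positive density, not even at leading order or at weak coupling.

Several of our tools are borrowed. The quasi-local inverse of the Liouvillian comes from \cite{HW,BMNS}, its use for dressing a conserved charge from \cite{BBDF,KS}, and the energy-momentum filtering of creation operators from \cite{Hae,BDN}. Redundant frames for non-trivial Bloch bundles appear in \cite{Ku}. Treating $\eps$ as a smooth variable on which translations act by $q\mapsto q+\eps y$ is the idea of the tangent groupoid \cite{Co}. The new element is to regard slowly varying creation operators, modulo those which annihilate the dressed vacuum, as a module over the Moyal algebra. On this module the many-body Liouvillian can be diagonalized order by order.

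The paper is organized along (i)--(iv), which occupy Sections~\ref{S2}--\ref{S5}. In Section~\ref{S6} we check the hypotheses for weakly interacting band insulators, and Section~\ref{S7} lists what remains open. The Appendix contains the locality estimates used throughout.

\section{General setting and construction of the dressed vacuum}\label{S2}

Let $\mathfrak A$ be the CAR algebra over $\ell^2(\Z^d,\C^\nu)$, with creation operators $a^*_{x,i}$ and lattice translations $\tau_y$. We put $\n_x=\sum_ia^*_{x,i}a_{x,i}$ and $\n=\n_0$. A real function $\chi$ on $\Z^d$ defines the gauge automorphism $\gamma_\chi a^*_{x,i}=e^{i\chi(x)}a^*_{x,i}$. An operator $O$ has charge $Q$ if $\gamma_\theta O=e^{iQ\theta}O$ for constant $\theta$.

Let $\mathbb E_r$ be the tracial conditional expectation onto the algebra $\mathfrak A_r$ of the cube $|x|_\infty\le r$, and let
\[
\|O\|_m=\|O\|+\sup_{r\in\mathbb N_0}\,(1+r)^m\|O-\mathbb E_rO\|\,.
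\]
The operators for which all these norms are finite form the Fr\'echet algebra $\D$ of almost local operators. Its part of charge $Q$ is denoted by $\D_Q$. On $\D$ we have the derivations $X_lO=\sum_xx_l[\n_x,O]$.

The crystal is specified by a strictly local, self-adjoint energy density $\h\in\D_0$, with Liouvillian $L_0O=\sum_y[\tau_y\h,O]$.

\medskip\noindent{\bf Condition (Gap).} There are a translation and gauge invariant state $\omega$ and $\Delta>0$ such that $\omega(O^*L_0O)\ge\Delta\,(\omega(O^*O)-|\omega(O)|^2)$ for all local $O$.
\medskip

We work in the GNS representation of $\omega$, with cyclic vector $\Omega$. Energy and quasi-momentum are defined by $HO\Omega=(L_0O)\Omega$ and $e^{-iy\cdot P}O\Omega=(\tau_yO)\Omega$. Then $H\ge0$ has kernel $\C\Omega$ and no spectrum in $(0,\Delta)$. Let $\Sigma\subset\R\times\T^d$ be the joint spectrum of $(H,P)$ on the closure of $\D_1\Omega$.

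\medskip\noindent{\bf Condition (Band).} $\Sigma$ contains a non-empty compact set $\Sr$ at positive distance from $\Sigma\setminus\Sr$. If $\Pb$ is the corresponding spectral projector, there are $b_1,\dots,b_M\in\D_1$ and $Z>0$ such that
\begin{equation}\label{res}
\sum_{x,\alpha}|\langle(\tau_xb_\alpha)\Omega,\psi\rangle|^2\ge Z\|\psi\|^2\qquad\text{for all }\psi\in\Ran\Pb\,.
\end{equation}

For $b_i=a^*_{0,i}$, (\ref{res}) says that the band shows up in the one-particle Green function with a residue bounded from below. This is the usual meaning of a quasi-particle. The band has to be isolated only at each fixed momentum, so its energy range may overlap with that of the remaining spectrum. Bands of holes are covered by exchanging $a$ and $a^*$.

The external potentials are real functions $A_l,\phi\in C^\infty_{\rm b}(\R\times\R^d)$ of the macroscopic variables $(t,q)$. The fields are $\E=-\nabla\phi-\partial_tA$ and $B_{il}=\partial_iA_l-\partial_lA_i$. We write $I_0$ for the closure of the interior of the set of times at which $A$ and $\phi$ vanish identically. From now on
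\[
\chi(x)=\int_0^1A(t,q+s\eps x)\cdot x\,ds\,,\qquad
\Hf(t,q,\eps)=\gamma_\chi\h+\phi(t,q)\,\n\,,
\]
and $\gamma_A$ stands for $\gamma_\chi$ at $\eps=0$. The precise form of (\ref{MB}) is $H^\eps(t)=\sum_x\tau_x\Hf(t,\eps x,\eps)$. A hopping term from $0$ to $x$ thereby acquires the usual phase $e^{i\chi(x)}$.

It is convenient to look at the system from all macroscopic points $q$ at once. Let
\[
\Sy=C^\infty_{\rm b}(\R\times\R^d\times[0,1],\D)\,,\qquad (T_yO)(t,q,\eps)=\tau_yO(t,q+\eps y,\eps)\,.
\]
We call the elements of $\Sy$ \emph{fields}, write $\Sy_Q$ for those of charge $Q$, and regard $\D$ as the constant fields. Scalar fields form the algebra $\mathcal R$. The notation $\Or(\eps^n)$ refers to the closed ideal $\eps^n\Sy$, or to its analogue in the space at hand. For $G\in\Sy_0$ we set
\[
L_GO=\sum_y[T_yG,O]\,,\qquad \LL=L_\Hf-i\eps\partial_t\,.
\]
These are continuous derivations of $\Sy$ commuting with $T_y$ (Lemma~\ref{Aloc}), and $\LL(O^*)=-(\LL O)^*$.

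The physical system is the slice $q=0$, where $L_\Hf=[H^\eps(t),\cdot\,]$. Its dynamics $\alpha_{s,t}$ is defined by $\eps\partial_t\alpha_{s,t}O=i\alpha_{s,t}[H^\eps(t),O]$ and $\alpha_{s,s}={\rm id}$. A state $\rho$ at time $0$ evolves into $\rho\circ\alpha_{0,t}$.

By a \emph{flow} we mean the value $\beta=\beta_1$ of the solution of $\partial_s\beta_s=i\beta_sL_{G(s)}$, $\beta_0={\rm id}$, where $G$ is a continuous path of self-adjoint elements of $\Sy_0$. Flows are automorphisms of $\Sy$ which act pointwise in $(t,q,\eps)$, preserve the charge and commute with $T_y$ (Lemma~\ref{Aflow}). Hence $\varpi=\omega\circ\beta$ is a family of gauge invariant states, and as a map $\Sy\to\mathcal R$ it commutes with $T_y$. Its value at $q=0$ is denoted by $\varpi_t$.

\begin{theorem}[Dressed vacuum]\label{Tvac}
Assume (Gap). There is a flow $\beta$ such that $\varpi=\omega\circ\beta$ has the following properties.
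\begin{enumerate}
\item[\rm(a)] For every $n$ there is $R_n\in\Sy_0$ with
\begin{equation}\label{stat}
\varpi(\LL O)+i\eps\,\partial_t\big(\varpi(O)\big)=\eps^n\varpi(L_{R_n}O)\qquad\text{for all }O\in\Sy\,.
\end{equation}
\item[\rm(b)] At $\eps=0$ the automorphism $\vartheta=\beta\gamma_A$ leaves $\omega$ invariant, i.e.\ $\varpi\circ\gamma_A=\omega$.
\item[\rm(c)] $\beta={\rm id}$ for $t\in I_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Call $O\in\D$ \emph{diagonal} if $\Omega$ is an eigenvector of both $O$ and $O^*$. Then $\omega([O,\cdot\,])=0$. Automorphisms which preserve $\omega$ preserve this property. Fix a real even $\zeta\in C_0^\infty(-\Delta,\Delta)$ equal to $1$ near $0$. Using Lemma~\ref{Afc}, let $\sD$ and $\sI$ be the functions $\zeta(\lambda)$ and $(1-\zeta(\lambda))/\lambda$ of $L_0$. Then
\begin{equation}\label{DI}
O=\sD O+L_0\sI O\,,\qquad \sD O\text{ is diagonal}\,,\qquad(\sI O)^*=-\sI(O^*)\,.
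\end{equation}
The operators $u_y=\sI[\tau_y\h,\h]$ and $v_y=\sI[\tau_y\h,\n]$ are self-adjoint and vanish for large $y$. They satisfy $\tau_{-y}u_y=-u_{-y}$ and, by charge conservation, $\sum_y\tau_{-y}v_y=0$. Therefore
\begin{equation}\label{div}
\h=\sD\h+\tfrac12\sum_y(1-\tau_{-y})u_y\,,\qquad \n=\sD\n+\sum_y(1-\tau_{-y})v_y\,.
\end{equation}

\medskip\noindent{\bf Step I. The vector potential at leading order.}
Insert (\ref{div}) into $\omega(X_lO)$ and sum by parts. This gives $\omega\circ X_l=\omega\circ L_{K_l}$ with $K_l=-\sum_yy_lv_y$. Let $\beta^{(1)}$ be the flow generated by $G(s)=-\gamma_{sA}(A\cdot K)$, where $A=A(t,q)$.

At $\eps=0$ we have $T_y=\tau_y$, and $\gamma_{sA}$ commutes with $\tau_y$ on $\D_0$. So $\vartheta_s=\beta_s^{(1)}\gamma_{sA}$ solves $\partial_s\vartheta_s=i\vartheta_s\delta$ with $\delta=A\cdot(X-L_K)$. Since $\delta$ does not depend on $s$, we get $\partial_u(\vartheta_{s+u}\vartheta_u^{-1})=0$. Thus $\vartheta_s$ has the group property and commutes with $\delta$. From $\omega\circ\delta=0$ we conclude that $\vartheta=\vartheta_1$ preserves $\omega$. We regard $\vartheta$ as an $\eps$-independent automorphism of $\Sy$. It commutes with $\tau_y$ on $\Sy_0$.

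\medskip\noindent{\bf Step II. The first order.}
By Lemma~\ref{Aflow}, every flow satisfies $\beta\LL\beta^{-1}=L_{\Hf^\beta}-i\eps\partial_t$ with a self-adjoint field $\Hf^\beta=\beta\Hf-\eps Y$. Write $G\sim G'$ if $\omega\circ L_G=\omega\circ L_{G'}$. If $\Hf^\beta\sim\eps^nR$, then (\ref{stat}) holds with $R_n=\beta^{-1}R$. We use three rules:
\[
G\sim0\ \text{ if all values of $G$ are diagonal},\qquad T_yG\sim G\,,\qquad L_GG'\sim-L_{G'}G\,.
\]
The third follows from the second. For $\beta=\beta^{(1)}$ we have $\Hf^\beta=\vartheta(\h+\phi\n)+\Or(\eps)$. Put $G_y=\vartheta(\frac12u_y+\phi v_y)$. By (\ref{div}),
\[
\vartheta(\h+\phi\n)\sim\sum_y(1-\tau_{-y})G_y\sim\sum_y(T_{-y}-\tau_{-y})G_y=\Or(\eps)\,.
\]
Hence $\Hf^{\beta}\sim\eps R$ with a self-adjoint $R$. On $I_0$ we have $\beta={\rm id}$ and $G_y$ does not depend on $q$, so $R=0$ there.

\medskip\noindent{\bf Step III. Induction and resummation.}
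Suppose that $\beta=\beta^{(n)}$ agrees with $\beta^{(1)}$ at $\eps=0$ and that $\Hf^\beta\sim\eps^nR$ with $R=R^*$. Put $R_0=R|_{\eps=0}$ and
\[
S_n=-i\,\eta(\eps/\eps_n)\,\vartheta\,\sI\,\vartheta^{-1}R_0\,,\qquad \beta^{(n+1)}=e^{i\eps^nL_{S_n}}\beta\,,
\]
where $\eta\in C_0^\infty(\R)$ is real and equal to $1$ near $0$. By (\ref{DI}), $S_n$ is self-adjoint. At $\eps=0$ the derivation $L_{\Hf^\beta}$ equals $\vartheta L_0\vartheta^{-1}$ on charge zero operators. Modulo $\Or(\eps^{n+1})$ we therefore obtain
\[
\Hf^{\beta^{(n+1)}}=\Hf^\beta+i\eps^nL_{S_n}\Hf^\beta
\sim\eps^n\big(R-iL_{\Hf^\beta}S_n\big)=\eps^n\,\vartheta\,\sD\,\vartheta^{-1}R_0\sim0\,.
\]
This is the induction step. If $R$ vanishes on $I_0$, so do $S_n$ and the new remainder.

Choose $\eps_n$ so small that the derivatives of $\eps^nS_n$ of order less than $n$ have $\|\cdot\|_n$-norm at most $4^{-n}$. Run $\beta^{(1)}$ on $s\in[\frac12,1]$ and $e^{i\eps^nL_{S_n}}$ on $[2^{-n-1},2^{-n}]$, reparametrized so that the generators vanish at the end points. The resulting generator is continuous on $[0,1]$ and defines a flow $\beta$. For each $n$, $\beta$ is the composition of $\beta^{(n)}$ with a flow whose generator is $\Or(\eps^n)$. Hence $\Hf^\beta=\Hf^{\beta^{(n)}}+\Or(\eps^n)$, and (a)--(c) follow.
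\end{proof}

\section{Reference space and dressed creation operators}\label{S3}

The reference space is $\ell^2(\Z^d,\C^M)$. Let $\B$ be the space of rapidly decreasing sequences $b=(b(y))_{y\in\Z^d}$ of matrices over $\mathcal R$, the size of the matrices being clear from the context. We set
\[
(bb')(z)=\sum_y\big(T_yb(z-y)\big)\,b'(y)\,,\qquad b^*(y)=T_y\,b(-y)^*\,.
\]
The kernel $\widehat b(x',x)=b(x'-x;t,\eps x,\eps)$ defines a $*$-representation by operators with $\|\widehat b\,\|\le\sum_y\sup\|b(y)\|$. We identify $b$ with its Weyl symbol
\[
b(t,q,k,\eps)=\sum_yb(y;t,q-\eps y/2,\eps)\,e^{-ik\cdot y}
\]
and also write $\widehat b={\rm Op}(b)$. In this way $\B$ consists of all $C_{\rm b}^\infty$ functions of $(t,q,k,\eps)$ with $k\in\T^d$, equipped with the Moyal product. In particular
\[
bb'=b\times b'-\tfrac{i\eps}2\{b,b'\}+\Or(\eps^2)\,,\qquad\{b,b'\}=\nabla_kb\cdot\nabla_qb'-\nabla_qb\cdot\nabla_kb'\,,
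\]
where $\times$ is the pointwise product. For scalar symbols $\frac i\eps[b,b']=\{b,b'\}+\Or(\eps^2)$.

For rows $c,c'$ with entries in $\Sy_1$, for $b\in\B$ and for $f\in\ell^2(\Z^d,\C^M)$ we define
\[
c\cdot b=\sum_y(T_yc)\,b(y)\,,\qquad
\langle c,c'\rangle(y)=\varpi\big((T_yc)^*c'\big)\,,\qquad
c(f)=\sum_x(T_xc)|_{q=0}\,f(x)\,.
\]
Lemmas~\ref{Aloc} and \ref{Acl} give $\langle c,c'\rangle\in\B$ and $\|c(f)\|\le C\|f\|$. Directly from the definitions,
\begin{equation}\label{mod}
\begin{gathered}
(c\cdot b)\cdot b'=c\cdot(bb')\,,\qquad \langle c,c'\cdot b\rangle=\langle c,c'\rangle b\,,\qquad\langle c,c'\rangle^*=\langle c',c\rangle\,,\\
(c\cdot b)(f)=c(\widehat bf)\,,\qquad \LL(c\cdot b)=(\LL c)\cdot b-i\eps\,c\cdot\partial_tb\,.
\end{gathered}
\end{equation}
Let $\langle\cdot,\cdot\rangle_0$ be the same pairing at $\eps=0$ with $\omega$ in place of $\varpi$. In charge one $\tau_y\gamma_A=e^{-iA\cdot y}\gamma_A\tau_y$. Hence at $\eps=0$
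\begin{equation}\label{zero}
(\gamma_Au)\cdot b(k-A)=\gamma_A(u\cdot b)\,,\quad
\langle\gamma_Au,\gamma_Av\rangle=\langle u,v\rangle_0(k-A)\,,\quad
\LL\gamma_Au=\gamma_A(L_0+\phi)u\,.
\end{equation}

We first describe the band of the unperturbed crystal.

\begin{lemma}\label{Lband}
Assume (Gap) and (Band). There are a row $w\in\D_1^M$ and smooth matrix functions $p=p^*=p^2$ and $h_0=h_0^*=ph_0p$ on $\T^d$ such that
\[
w\cdot p=w\,,\qquad\langle w,w\rangle_0=p\,,\qquad(L_0w-w\cdot h_0)\Omega=0\,,
\]
and $f\mapsto w(f)\Omega$ maps $\Ran\widehat p$ unitarily onto $\Ran\Pb$. Moreover there is a continuous linear map $r\mapsto u$ on $\D_1^M$ such that $\langle w,r\rangle_0=0$ implies
\begin{equation}\label{hom}
\langle w,u\rangle_0=0\,,\qquad u\cdot p=u\,,\qquad(L_0u-u\cdot h_0-r\cdot p)\Omega=0\,.
\end{equation}
\end{lemma}

\begin{proof}
Take $\eta\in C_0^\infty(\R\times\T^d)$ equal to $1$ near $\Sr$ and to $0$ on $\Sigma\setminus\Sr$. Let $b'_\alpha=\eta(L_0,P)b_\alpha$ and $Wf=b'(f)\Omega$. By (\ref{res}), $\Ran W=\Ran\Pb$ and $WW^*\ge Z\Pb$. The operator $W^*W$ is the Fourier multiplier given by the smooth matrix $G=\langle b',b'\rangle_0$. So every $G(k)$ has its spectrum in $\{0\}\cup[Z,\infty)$. The projector $p(k)$ onto $\Ran G(k)$ is therefore smooth. The row $w=b'\cdot(G^{-1/2}p)$ and $h_0=\langle w,L_0w\rangle_0$ have the stated properties.

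The spectrum of $h_0(k)$ on $\Ran p(k)$ is the fibre of $\Sr$ over $k$. Hence
\[
F(\lambda,k)=(1-\eta(\lambda,k))\,(\lambda-h_0(k))^{-1}p(k)
\]
belongs to $C^\infty_{\rm b}$. Set $u_\beta=\sum_\alpha F_{\alpha\beta}(L_0,P)r_\alpha$. Then (\ref{hom}) follows from $Fp=F$, from $F(\lambda-h_0)=(1-\eta)p$ and from $\Pb r_\alpha\Omega=0$.
\end{proof}

The bundle $\Ran p(k)$ need not be trivial, which is why we allow $M$ to exceed the rank of $p$.

Next we single out the fields which do not excite the dressed vacuum. Let $\N$ be the set of $O\in\Sy$ with $\varpi(O^*O)=0$. Let $\N_n$ be the set with $\varpi(O^*O)=\Or(\eps^{2n})$, and $\N_\infty=\bigcap_n\N_n$. We use the same symbols for rows with entries in these sets.

\begin{lemma}\label{Lnull}
$\N_n=\N+\eps^n\Sy$ for $n<\infty$. For $n\le\infty$, $\N_n$ is invariant under $c\mapsto c\cdot b$ and under $\LL$, and $\langle c,z\rangle=\Or(\eps^n)$ for $z\in\N_n$.
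\end{lemma}

\begin{proof}
We have $\varpi(O^*O)=\|(\beta O)\Omega\|^2$. Thus $O\in\N_n$ if and only if the Taylor polynomial of $\beta O$ in $\eps$ of degree $n-1$ annihilates $\Omega$. Applying $\beta^{-1}$ to this polynomial and to the remainder gives the decomposition. The set $\N$ is a closed $T$-invariant left ideal, which yields the claims about $c\cdot b$ and $\langle c,z\rangle$. If $z\in\N$ and $O=\LL z$, then by (\ref{stat})
\[
\varpi(O^*O)=\varpi\big(\LL(O^*z)\big)+\varpi\big((\LL O)^*z\big)=\Or(\eps^\infty)\,,
\]
because $\varpi(O'z)=0$ for every $O'$. So $\LL\N\subset\N_\infty$.
\end{proof}

\begin{theorem}[Space-adiabatic theorem]\label{Tc}
Assume (Gap) and (Band). There are $c\in\Sy_1^M$ and $h=h^*\in\B$ such that, with $\pi=\langle c,c\rangle$,
\begin{gather}
c\cdot\pi-c\in\N_\infty\,,\qquad\LL c-c\cdot h\in\N_\infty\,,\label{inter}\\
\pi^2=\pi+\Or(\eps^\infty)\,,\qquad i\eps\,\partial_t\pi=[h,\pi]+\Or(\eps^\infty)\,.\label{proj}
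\end{gather}
At $\eps=0$ one has $c=\gamma_Aw$, $\pi=p(k-A)$ and
\begin{equation}\label{peierls}
h=h_0(k-A(t,q))+\phi(t,q)\,p(k-A(t,q))\,.
\end{equation}
For $t\in I_0$ and all $\eps$ one has $c=w$, $\pi=p$ and $h=h_0$.
\end{theorem}

\begin{proof}
For a row $c$ write $G=\langle c,c\rangle$ and $\Pi^\perp v=v-c\cdot\langle c,v\rangle$. Consider the properties
\[
({\rm a}_n)\quad c\cdot(1-G)\in\N_n\,,\qquad\qquad({\rm b}_n)\quad\Pi^\perp\LL c\in\N_n\,.
\]
By (\ref{zero}) and Lemma~\ref{Lband} they hold for $c=\gamma_Aw$ and $n=1$. We raise $n$ by one through corrections of order $\eps^n$.

\medskip\noindent{\bf Step I. Normalization.}
Assume $({\rm a}_n)$ and $({\rm b}_n)$, and let $c'=c\cdot\frac12G(5-3G)$. Then $c'-c=c\cdot\frac12(1-G)(3G-2)\in\N_n$, so $({\rm b}_n)$ persists. The new Gram matrix is $G'=\frac14G^3(5-3G)^2$, and the polynomial $1-G'$ is divisible by $(1-G)^2$. Hence $c'\cdot(1-G')$ is the product of $c\cdot(1-G)\in\N_n$, of $G(1-G)=\langle c,c\cdot(1-G)\rangle=\Or(\eps^n)$ and of a polynomial in $G$. It therefore lies in $\N_{2n}$, which gives $({\rm a}_{n+1})$. By Lemma~\ref{Lnull} we may subtract an element of $\N$ from $c'$ so that $c'-c=\Or(\eps^n)$. This affects neither property.

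\medskip\noindent{\bf Step II. Invariance.}
Assume $({\rm a}_{n+1})$ and $({\rm b}_n)$. Put $\tilde h=\langle c,\LL c\rangle$ and decompose $z=\LL c-c\cdot\tilde h$ as $z=z'+\eps^n\tilde r$ with $z'\in\N$. By (\ref{mod}) and Lemma~\ref{Lnull},
\begin{align*}
\langle c,z\rangle&=\langle c\cdot(1-G),\LL c\rangle=\Or(\eps^{n+1})\,,\\
z\cdot(1-G)&=\Pi^\perp\LL\big(c\cdot(1-G)\big)-i\eps\,c\cdot(1-G)\,\partial_tG\in\N_{n+1}\,.
\end{align*}
In view of (\ref{zero}), $r=\gamma_A^{-1}\tilde r|_{\eps=0}$ thus satisfies $\langle w,r\rangle_0=0$ and $(r-r\cdot p)\Omega=0$. Let $u(t,q)$ be the corresponding solution of (\ref{hom}) and set $c'=c-\eps^n\gamma_Au$.

The first two relations in (\ref{hom}) give $G'=G+\Or(\eps^{n+1})$ and show that $({\rm a}_{n+1})$ persists. At $\eps=0$, $\tilde h$ is given by (\ref{peierls}). So the third relation gives $\LL c'-c'\cdot\tilde h\in\N_{n+1}$. Applying $\Pi^\perp$, now formed with $c'$, and using $({\rm a}_{n+1})$, we obtain $({\rm b}_{n+1})$.

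\medskip\noindent{\bf Step III. Resummation.}
Borel's lemma in the Fr\'echet space $\Sy_1^M$ yields a row $c$ satisfying $({\rm a}_n)$ and $({\rm b}_n)$ for all $n$. On $I_0$ all corrections vanish. Indeed, there $\beta={\rm id}$, $w\cdot(1-p)=0$, and $z$ is independent of $\eps$ and annihilates $\Omega$.

The rest of the argument is modulo $\Or(\eps^\infty)$. We have $\pi^2=\pi$ and $\pi\tilde h=\tilde h$. Applying (\ref{stat}) to $(T_yc)^*c$ gives $\tilde h-\tilde h^*=-i\eps\partial_t\pi$. Since $\partial_t\pi=(1-\pi)\partial_t\pi+(\partial_t\pi)(1-\pi)$, the symbol $\tilde h+i\eps(1-\pi)\partial_t\pi$ is self-adjoint to all orders. Let $h$ be its self-adjoint part. Then $c\cdot h-c\cdot\tilde h\in\N_\infty$, which proves (\ref{inter}). Finally $\pi h=\tilde h$ and $h\pi=\tilde h^*$, which proves (\ref{proj}).
\end{proof}

\section{Effective dynamics}\label{S4}

\subsection{The effective Hamiltonian}

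Let $f_1,\dots,f_N$ be normalized solutions of the one-particle equation
\begin{equation}\label{eff}
i\eps\,\partial_tf(t)=\widehat h(t)f(t)\,.
\end{equation}
We add $N$ electrons with these wave functions to the dressed vacuum,
\[
\Phi(t)=c(f_1(t))\cdots c(f_N(t))\,,\qquad\rho_t(O)=\varpi_t\big(\Phi(t)^*O\,\Phi(t)\big)\,.
\]
The chance that two of them are close to each other is measured by
\[
\Xi_n(t)=\sum_{i<j}\Big(\sum_{x,y}(1+|x-y|)^{-n}\,|f_i(t,x)|^2\,|f_j(t,y)|^2\Big)^{1/2}.
\]
For $N\le1$ this is zero.

\begin{theorem}\label{Tdyn}
Assume (Gap) and (Band). For all $n,N\in\mathbb N_0$ there is $C<\infty$ such that
\begin{equation}\label{main}
\big|\rho_0(\alpha_{0,t}O)-\rho_t(O)\big|\le C\|O\|\Big(\eps^n\big(\ell+t/\eps\big)^{d+2}+\frac1\eps\int_0^t\Xi_n(s)\,ds\Big)
\end{equation}
for all $\eps\in(0,1]$, all $t\ge0$, all normalized solutions $f_i$ of (\ref{eff}) and all $O$ supported in a cube of side $\ell\ge1$.
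\end{theorem}

\begin{remark}
For $N=1$ the error is $\Or(\eps^\infty)$ whenever $t$ and $\ell$ are bounded by powers of $1/\eps$. The same holds for $N\geq2$ as long as the wave packets stay a distance $\eps^{-\delta}$ apart, $\delta>0$, up to tails of size $\Or(\eps^\infty)$.

If $0\in I_0$, then $\rho_0$ for $N=1$ is the state of the vector $w(f)\Omega$, and every vector of $\Ran\Pb$ has this form. If also $t\in I_0$, then (\ref{main}) says that after the potentials have been switched off the system is in the band state $w(f(t))\Omega$. Interband transitions and pair creation are thus invisible to any order in $\eps$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{Tdyn}]
Both sides are continuous in $f_i(0)\in\ell^2$. So we may take $f_i(0)$ rapidly decreasing, a property preserved by (\ref{eff}). Then $\Phi(s)$ is continuously differentiable in $\D$, and so is $O(s)=\alpha_{s,t}O$. The latter satisfies $\LL O(s)=0$. By (\ref{stat}) at $q=0$,
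\[
-i\eps\,\frac d{ds}\,\varpi_s\big(\Phi^*O(s)\Phi\big)
=\varpi_s\big(\Phi^*O(s)\,\LL\Phi-(\LL\Phi)^*O(s)\Phi\big)-\eps^n\varpi_s\big(L_{R_n}(\Phi^*O(s)\Phi)\big)\,.
\]
Since $L_{R_n}(c(f))=(L_{R_n}c)(f)$, Lemma~\ref{Aloc} bounds $\|\Phi\|$ and $\|L_{R_n}\Phi\|$ by a constant. By (\ref{LR}), $\|L_{R_n}O(s)\|\le C\|O\|(\ell+t/\eps)^{d+1}$. Write $\|O\|_\varpi=\varpi_s(O^*O)^{1/2}$. After integration over $s\in[0,t]$, (\ref{main}) follows once we show
\begin{equation}\label{LPhi}
\|\LL\Phi\|_\varpi\le C(\eps^n+\Xi_n)\,.
\end{equation}

By (\ref{mod}) and (\ref{eff}), $\LL(c(f_i))=z(f_i)$ with $z=\LL c-c\cdot h\in\N_\infty$. Lemmas~\ref{Lnull} and \ref{Aloc} give $\|z(f_i)\|_\varpi\le C\eps^n$. In each term of $\LL\Phi$ we move $z(f_i)$ to the right end, where this bound applies. What is left are terms containing, for $i<j$, the anticommutator
\[
\{z(f_i),c(f_j)\}=\sum_yV_y(F_y)\,,\qquad V_y=\{z,T_yc\}\,,\qquad F_y(x)=f_i(x)f_j(x+y)\,.
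\]
Here component indices are suppressed, and $V(F)=\sum_xF(x)\,(T_xV)|_{q=0}$ as before.

A field $V$ of charge $2$ has zero expectation, so Lemma~\ref{Acl} gives $\|V(F)\|_\varpi\le C_V\|F\|$. The commutator $[V(F),c(f)]=\sum_x[V,T_xc]\big(Ff(\cdot+x)\big)$ is built from odd fields, so its norm is at most $C_V\|F\|\,\|f\|$ by Lemma~\ref{Aloc}. In both bounds $C_V$ is a continuous seminorm of $V$. Commuting $V_y(F_y)$ to the right end, we bound the term by $C\sum_yC_{V_y}\|F_y\|$. As $C_{V_y}$ decreases rapidly in $y$, the Cauchy--Schwarz inequality gives (\ref{LPhi}).
\end{proof}

\subsection{First order terms and form factors}\label{S42}

From here to the end of Section~\ref{S5} we assume that $p$ has rank one, so that $h_0=Ep$ with a smooth function $E$. Let $J_l=-iX_l\h$ be the current density.

Let $U\subset\T^d$ be a small ball. Choose a smooth column $s_0=ps_0$ with $|s_0|=1$ on $U$, such that $E$ oscillates by less than $\Delta/2$ on its support. Take $\xi\in C_0^\infty(\R)$ equal to $1$ on $E({\rm supp}\,s_0)$ and supported in an interval shorter than $\Delta$. The operator $w^\flat=\xi(L_0)(w\cdot s_0)$ creates the same vector as $w\cdot s_0$. The \emph{form factor} of $O\in\D_0$ is
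\[
F_O(k',k)=\sum_{x,y}e^{-ik'\cdot y+ik\cdot x}\,\omega\big((\tau_yw^\flat)^*\,(O-\omega(O))\,\tau_xw^\flat\big)\,.
\]
It is smooth by Lemma~\ref{Acl}. For $k,k'\in U$ it is the connected matrix element of $O$ between the exact quasi-particle states of momenta $k$ and $k'$. We shall see that on $U$
\begin{equation}\label{ward}
F_\n(k,k)=1\,,\qquad F_{J_l}(k,k)=\partial_lE(k)\,.
\end{equation}
Write $D_iF(k)=i\,\partial_{k_i}F(k',k)|_{k'=k}$ and define on $U$
\begin{equation}\label{geom}
\begin{gathered}
\A_i=D_iF_\n\,,\qquad\F_{il}=\partial_i\A_l-\partial_l\A_i\,,\qquad\mathfrak d=\A-i\,s_0^*\nabla s_0\,,\\
\M_{il}=\tfrac12\big(D_i(F_{J_l}/F_\n)-D_l(F_{J_i}/F_\n)\big)\,.
\end{gathered}
\end{equation}
These quantities are real, by (\ref{ward}) and $\overline{F_O(k',k)}=F_{O^*}(k,k')$. Replacing $s_0$ by $e^{i\theta}s_0$ multiplies $F_O$ by $e^{-i\theta(k')+i\theta(k)}$ and changes $\A$ to $\A-\nabla\theta$. Hence $\F$, $\M$ and $\mathfrak d$ are smooth functions on all of $\T^d$.

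\begin{remark}
Consider independent electrons with Bloch matrix $H(k)$ and eigenvector $s_0=u_k$, each hopping term being shared equally between its end points. Then $F_\n=\langle u_{k'},u_k\rangle$, $\mathfrak d=0$ and $\M_{il}=-{\rm Im}\langle\partial_iu,(H-E)\partial_lu\rangle$, and one recovers the coefficients of \cite{SN,PST2}. In general $\F$ differs from the curvature of the projector $p$ by the curl of $\mathfrak d$. The vector $\mathfrak d$ is the displacement of the quasi-particle's centre of charge from the position variable of the reference space.
\end{remark}

Put $\kappa_0=k-A(t,q)$ and $\U=\{(t,q,k):\kappa_0\in U\}$. We say that an identity between symbols holds \emph{on $\U$} if it holds there for all Taylor coefficients in $\eps$. This notion is compatible with the Moyal product.

A \emph{frame} is a column $s\in\B$ with $\pi s=s+\Or(\eps^\infty)$, with $s|_{\eps=0}=s_0(\kappa_0)$ and with $s^*s=1$ on $\U$. Frames exist. Indeed, $s'=\pi s_0(\kappa_0)$ satisfies $s'^*s'=1+\eps b$ on $\U$ with some $b=b^*\in\B$, and we may take for $s$ a resummation of $s'(1+\eps b)^{-1/2}$. On $\U$ the symbol $\pi-ss^*$ is idempotent and vanishes at $\eps=0$. Hence $ss^*=\pi$ on $\U$. We write
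\[
a_s=s^*as\quad\text{for }a\in\B\,,\qquad h^s=s^*hs-i\eps\,s^*\partial_ts\,.
\]
The excess charge, tested with $g\in C_0^\infty(\R^d)$, is represented by the symbol $\Gamma=\Gamma[c,c]$, where
\begin{equation}\label{Gam}
\Gamma[c,c'](y)=\sum_xg(q+\eps x)\,\varpi\big((T_yc)^*\,(\n_x-\varpi(\n_x))\,c'\big)\,.
\end{equation}
It belongs to $\B$ by Lemma~\ref{Acl}. Moreover $\Gamma[c\cdot b,c'\cdot b']=b^*\Gamma[c,c']b'$, and $\Gamma[c,c']=\Or(\eps^\infty)$ if one of the arguments lies in $\N_\infty$. In particular $\Gamma=\pi\Gamma\pi+\Or(\eps^\infty)$.

\begin{proposition}\label{Pfirst}
The identities (\ref{ward}) hold. For every frame one has on $\U$, with $E,\A,\M$ evaluated at $\kappa_0$,
\begin{align}
h^s&=E+\phi-\eps\big(\E_i\A_i+B_{il}\,\A_i\,\partial_lE+\tfrac12B_{il}\M_{il}\big)+\Or(\eps^2)\,,\label{h1}\\
\Gamma_s&=g+\eps\,\nabla g\cdot\A+\Or(\eps^2)\,.\label{g1}
\end{align}
\end{proposition}

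\begin{proof}
{\bf Step I. The unperturbed crystal.}
Let $z_0=L_0w^\flat-w^\flat\cdot E$, so that $z_0\Omega=0$. The operators $\tau_yw^\flat$ and $z_0$ lie in the range of $\xi(L_0)$, so they transfer only energies in ${\rm supp}\,\xi$. Therefore $(\tau_yw^\flat)^*w^\flat$, $(\tau_yw^\flat)^*z_0$ and their adjoints transfer energies in $(-\Delta,\Delta)$. By (Gap) they are diagonal. Consequently, for $O\in\D_0$,
\[
\omega\big((\tau_yw^\flat)^*[\tau_xO,w^\flat]\big)=\omega\big((\tau_yw^\flat)^*\,\tau_x(O-\omega(O))\,w^\flat\big)\,.
\]
Summation over $x$ and Fourier transformation in $y$ give
\begin{equation}\label{FF}
\Big\langle w^\flat,\sum_x[\tau_xO,w^\flat]\Big\rangle_0=F_O(k,k)\,,\qquad
\Big\langle w^\flat,\sum_xx_i[\tau_xO,w^\flat]\Big\rangle_0=D_iF_O(k)\,.
\end{equation}
For $O=\n$ this yields, on $U$, $F_\n(k,k)=1$ and $\langle w^\flat,X_lw^\flat\rangle_0=\A_l$.

For the current we use $\sum_x[\tau_xJ_l,\cdot\,]=i(L_0X_l-X_lL_0)$ and
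\[
X_lL_0w^\flat=(X_lw^\flat)\cdot E+w^\flat\cdot(i\partial_lE)+X_lz_0\,.
\]
Here $\langle w^\flat,X_lz_0\rangle_0=0$, because $z_0\Omega=0$ and $(\tau_yw^\flat)^*z_0$ is diagonal. Also $\langle w^\flat,L_0v\rangle_0=E\langle w^\flat,v\rangle_0$ for every $v\in\D_1$. Hence $F_{J_l}(k,k)=\partial_lE$ on $U$.

\medskip\noindent{\bf Step II. Expansion in the radial gauge.}
Let $\chi'$ be the function $\chi$ with $q$ replaced by $q+\eps y$. By Stokes' theorem for the triangle with corners $0,y,y+x$,
\[
\chi(y)+\chi'(x)-\chi(y+x)=\tfrac\eps2B_{il}\,y_ix_l+\Or(\eps^2)\,.
\]
For $O\in\D_Q$ it follows that
\begin{equation}\label{mag}
T_y\gamma_\chi O=e^{-iQ\chi(y)}\,\gamma_\chi\tau_y\big(O+\tfrac{i\eps}2B_{il}\,y_iX_lO+\Or(\eps^2)\big)\,.
\end{equation}
The remainders grow at most polynomially in $x$ and $y$, so they are harmless in the sums below. Applying (\ref{mag}) to $\h$, and using $X_l\h=iJ_l$, we find on charge one operators
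\[
\gamma_\chi^{-1}\LL\gamma_\chi=L_0+\phi-i\eps\partial_t+\eps\sum_x[v_x,\cdot\,]+\Or(\eps^2)\,,\qquad
v_x=-\E_ix_i\,\n_x-\tfrac12B_{il}\,x_i\,\tau_xJ_l\,.
\]
The field $c\cdot s-\gamma_\chi w^\flat$ lies in $\N_1$. By Lemma~\ref{Lnull}, $c\cdot s$ therefore agrees modulo $\N$ with $c^\flat=\gamma_\chi(w^\flat+\eps w_1)$ for some $w_1\in\Sy_1$. By Theorem~\ref{Tc}, $\langle c^\flat,c^\flat\rangle=1$ and $\langle c^\flat,\LL c^\flat\rangle=h^s$ on $\U$.

Define $e\in\B$ by $e(y)=e^{i\chi(y)}\check E(y)+\phi\,\delta_{y,0}$, where $\check E(y)$ are the Fourier coefficients of $E$. Its Weyl symbol is $E(\kappa_0)+\phi+\Or(\eps^2)$. On $\U$ we have
\[
h^s-e=\langle c^\flat,\LL c^\flat-c^\flat\cdot e\rangle\,.
\]
By (\ref{mag}), $\LL c^\flat-c^\flat\cdot e=\gamma_\chi(z_0+\eps z_1+\Or(\eps^2))$, where, with $w_1$ taken at $\eps=0$,
\[
z_1=L_0w_1-w_1\cdot E+\sum_x[v_x,w^\flat]+\tfrac12B_{il}\,(X_lw^\flat)\cdot\partial_iE\,.
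\]

\medskip\noindent{\bf Step III. The polarization of the vacuum drops out.}
By Theorem~\ref{Tvac}(b), $\varpi\circ\gamma_\chi=\omega\circ\Theta$, where the automorphism $\Theta=\vartheta^{-1}\beta\gamma_\chi$ is the identity at $\eps=0$. Hence $\varpi\circ\gamma_\chi=\omega+\eps\,\omega\circ\delta+\Or(\eps^2)$, where $\delta$ is a continuous derivation of $\D$ for each $(t,q)$. By Lemma~\ref{Ader}, $\omega\circ\delta$ vanishes on the diagonal operator $(\tau_yw^\flat)^*z_0$. The other terms of order at most one which contain $z_0$ vanish because $z_0\Omega=0$. Thus
\[
h^s-e=\eps\,\langle w^\flat,z_1\rangle_0(\kappa_0)+\Or(\eps^2)\qquad\text{on }\U\,.
\]
The terms with $w_1$ cancel, and (\ref{FF}) gives
\[
\langle w^\flat,z_1\rangle_0=-\E_i\A_i-\tfrac12B_{il}\,D_iF_{J_l}+\tfrac12B_{il}\,\A_l\,\partial_iE\,.
\]
By (\ref{ward}), $D_iF_{J_l}=D_i(F_{J_l}/F_\n)+\A_i\partial_lE$. The antisymmetry of $B$ now yields (\ref{h1}).

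Finally, $\Gamma_s=\Gamma[c^\flat,c^\flat]$. Expand $g(q+\eps x)$ in (\ref{Gam}). By Lemma~\ref{Acl}, $\sum_x\varpi(O(\n_x-\varpi(\n_x)))=\sum_x\varpi([O^-,\n_x])=0$ for $O\in\Sy_0$. So the term $g(q)$ contributes exactly $\langle c^\flat,c^\flat\rangle g$. In the term $\eps x\cdot\nabla g$ we may evaluate the expectation at $\eps=0$, and obtain $\eps\nabla g\cdot\A(\kappa_0)$. This proves (\ref{g1}).
\end{proof}

\section{Semiclassical analysis}\label{S5}

For small $\eps$ the equations (\ref{sc}), with the coefficients (\ref{geom}), can be solved for $(\dot r,\dot\kappa)$. They define a vector field in $C_{\rm b}^\infty$. We compare its flow with the motion of the charge
\[
\varrho_g=\sum_xg(\eps x)\,\n_x\,,\qquad g\in C_0^\infty(\R^d)\,.
\]

\begin{theorem}[Semiclassical model]\label{Tsc}
Assume (Gap) and (Band), with $p$ of rank one, and let $A,\phi$ vanish for $t\le0$. Put $g_t(q,k)=g(r(t))$, where $(r,\kappa)$ is the solution of (\ref{sc}) with
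\[
r(0)=q+\eps\,\mathfrak d(k)\,,\qquad\kappa(0)=k\,.
\]
For every $t_0<\infty$ there are $C,\eps_0>0$ such that
\begin{equation}\label{eg}
\Big|\big\langle\psi,\alpha_{0,t}(\varrho_g)\,\psi\big\rangle-\omega\big(\alpha_{0,t}(\varrho_g)\big)-\big\langle f,{\rm Op}(g_t)f\big\rangle\Big|\le C\eps^2
\end{equation}
for all $\eps\le\eps_0$, all $t\in[0,t_0]$ and all unit vectors $\psi=w(f)\Omega\in\Ran\Pb$ with $f=\widehat pf$.
\end{theorem}

The first two terms in (\ref{eg}) are the charge of the crystal with and without the additional electron, both evolved with the full many-body dynamics. The third is the average of $g(r(t))$ over the Wigner function of $f$.

\begin{proof}
We restrict time to $[0,t_0]$ and $\eps$ to $[0,\eps_0]$. Once the symbols (\ref{h1}) and (\ref{g1}) are known, the argument follows the one-particle case \cite{PST2,ST}.

\medskip\noindent{\bf Step I. Reduction to one particle.}
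The operator $\varrho_g$ has norm $\Or(\eps^{-d})$ and is supported in a cube of side $\Or(1/\eps)$. Let $f(\cdot)$ solve (\ref{eff}) with $f(0)=f$. We apply Theorem~\ref{Tdyn} to $\varrho_g$ with $N=0$ and $N=1$, and to $O=1$ with $N=1$. It shows that the first two terms in (\ref{eg}) equal, up to $\Or(\eps^\infty)$,
\[
\rho_t(\varrho_g)-\varpi_t(\varrho_g)\rho_t(1)=\langle f(t),\widehat\Gamma(t)f(t)\rangle\,.
\]
Let $\mathcal C$ be the set of $a\in\B$ with $a=\pi a\pi+\Or(\eps^\infty)$. For $a\in\mathcal C$ the commutator $[h,a]$ vanishes at $\eps=0$, since $p$ has rank one. So $\dot a:=\partial_ta+\frac i\eps[h,a]$ is a symbol, and it lies in $\mathcal C$ by (\ref{proj}). We have $\frac d{dt}\langle f(t),\widehat af(t)\rangle=\langle f(t),{\rm Op}(\dot a)f(t)\rangle$. On $\U$, inserting $a=sa_ss^*$ gives
\begin{equation}\label{heis}
(\dot a)_s=\partial_ta_s+\tfrac i\eps[h^s,a_s]=\partial_ta_s+\{h^s,a_s\}+\Or(\eps^2)\,.
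\end{equation}

\medskip\noindent{\bf Step II. Covariant variables.}
On $\U$ define $\Psi:(t,q,k)\mapsto(t,r,\kappa)$ by
\[
r=q+\eps\A(\kappa_0)\,,\qquad\kappa_l=\kappa_{0,l}+\eps B_{li}(t,q)\,\A_i(\kappa_0)\,.
\]
We say that $a\in\mathcal C$ \emph{represents} a function $\mathbf a(t,r,\kappa,\eps)\in C_{\rm b}^\infty$ if $a_s=\mathbf a\circ\Psi+\Or(\eps^2)$ on $\U$ for every frame. Two symbols representing the same function differ by $\Or(\eps^2)$. By (\ref{g1}), $\Gamma$ represents $g(r)$.

Every $\mathbf a$ is represented by some $Q(\mathbf a)\in\mathcal C$. To see this let $a=\pi\,\mathbf a(t,q,\kappa_0,\eps)\,\pi$ and write $a_s-\mathbf a\circ\Psi=\eps\sigma+\Or(\eps^2)$. Where two frames overlap, $s'=su$ with a unitary scalar symbol $u$ that is locally of the form $e^{i\theta(\kappa_0)}+\Or(\eps)$. Hence, modulo $\Or(\eps^2)$,
\[
a_{s'}-a_s=\eps\{a_s,\theta(\kappa_0)\}=-\eps\big(\partial_{r_i}\mathbf a+\partial_{\kappa_l}\mathbf a\,B_{li}\big)\,\partial_i\theta\,.
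\]
Since $\A'=\A-\nabla\theta$, the function $\mathbf a\circ\Psi$ changes by the same amount. Thus $\sigma$ is independent of the frame and globally defined. We set $Q(\mathbf a)=a-\eps\pi\sigma\pi$.

At $t=0$ we have $\pi=p$ and $B=0$, and we may take $s=s_0$. The Moyal expansion gives $s_0^*bs_0=b+i\eps\,(s_0^*\nabla s_0)\cdot\nabla_qb+\Or(\eps^2)$ on $U$ for scalar $b$. Therefore
\begin{equation}\label{Q0}
Q(\mathbf a)|_{t=0}=p\;\mathbf a\big(0,q+\eps\mathfrak d(k),k,\eps\big)\;p+\Or(\eps^2)\,,
\end{equation}
the products being Moyal products.

\medskip\noindent{\bf Step III. The classical flow.}
The vector field $\partial_t+\{h^s,\cdot\,\}$ spans the kernel of the differential of
\[
k\cdot dq-h^s\,dt=\kappa_0\cdot dq+(A\cdot dq-\phi\,dt)-(h^s-\phi)\,dt\,.
\]
We express this form in the variables $(r,\kappa)$, modulo exact forms and $\Or(\eps^2)$. The first term becomes $\kappa\cdot dr+\eps B_{il}\A_i\,dr_l+\eps\A\cdot d\kappa$. By Cartan's formula the second becomes $A\cdot dr-\phi\,dt-\eps B_{il}\A_i\,dr_l-\eps\E_i\A_i\,dt$, with $A,\phi$ now evaluated at $r$. By (\ref{h1}), $h^s-\phi=H_{\rm sc}-\eps\E_i\A_i$. The sum is
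\[
\big(\kappa+A(t,r)\big)\cdot dr+\eps\A(\kappa)\cdot d\kappa-\big(\phi(t,r)+H_{\rm sc}\big)\,dt\,,
\]
and its Euler--Lagrange equations are (\ref{sc}). The differentials of both forms are non-degenerate at fixed $t$. Hence $\Psi$ carries $\partial_t+\{h^s,\cdot\,\}$ into the vector field of (\ref{sc}) up to $\Or(\eps^2)$.

Now fix $t$. Let $\mathbf a(t',r,\kappa,\eps)$ be the value of $g$ at the position reached at time $t$ by the solution of (\ref{sc}) that passes through $(r,\kappa)$ at time $t'$. This function is constant along solutions, and it is bounded in $C_{\rm b}^\infty$ uniformly in $t\in[0,t_0]$. Put $a=Q(\mathbf a)$. By (\ref{heis}), $\dot a$ represents $0$, so $\dot a=\Or(\eps^2)$. At $t'=t$ we have $a=\Gamma+\Or(\eps^2)$. Thus
\[
\langle f(t),\widehat\Gamma(t)f(t)\rangle=\langle f,\widehat a(0)f\rangle+\Or(\eps^2)\,,
\]
and (\ref{Q0}) together with $\widehat pf=f$ gives (\ref{eg}).
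\end{proof}

\section{Weakly interacting band insulators}\label{S6}

So far the strength of the interaction was irrelevant. When it is small, the hypotheses can be read off from the band structure.

Let $\h_\lambda=\h_{\rm free}+\lambda v$. Here $\h_{\rm free}$ is a finite-range quadratic density whose Bloch matrix $H_{\rm free}(k)$ is invertible for all $k$, and $v\in\D_0$ is local and self-adjoint. Let $P_\pm$ be the positive and negative spectral projectors of $H_{\rm free}$, and $e_\pm$ the distances from $0$ to the corresponding parts of its spectrum.

\begin{theorem}\label{Tweak}
Suppose that a group of positive bands of $H_{\rm free}$ is separated from the other bands at every $k$ and lies strictly below $2e_++e_-$. Then for small $|\lambda|$ the density $\h_\lambda$ satisfies (Gap) and (Band) with $b_i=a^*_{0,i}$. The projector $p(k)$ converges uniformly to the Bloch projector of the group as $\lambda\to0$.
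\end{theorem}

Theorems~\ref{Tvac}, \ref{Tc}, \ref{Tdyn} and, for a single band, \ref{Tsc} thus apply with a range of $\lambda$ independent of $\eps$. Examples with non-zero Chern number are obtained by flattening the bands of a two-band Chern insulator and truncating the hopping at a large range.

\begin{proof}
{\bf Step I. The ground state.}
De Roeck and Salmhofer \cite[Theorem~1]{DS} prove that, for $|\lambda|$ small, the Hamiltonians on the tori $(\Z/L\Z)^d$ have simple ground states with a gap $\Delta>0$ independent of $L$ and $\lambda$; see also \cite{H}. By first order perturbation theory these states satisfy $\partial_\lambda\omega_\lambda=i\,\omega_\lambda\circ L_{K_\lambda}$ with $K_\lambda=-i\sI_\lambda v$. This is the spectral flow of \cite{BMNS}.

By the Lieb--Robinson bound $K_\lambda$ is almost local uniformly in $L$ and converges to its infinite volume version. So every limit point of the ground states, as a function of $\lambda$, solves the same equation in infinite volume. It therefore equals $\omega_\lambda=\omega_0\circ\beta_\lambda$, where $\beta_\lambda$ is the flow generated by $K_\lambda$ and $\omega_0$ is the free Fermi sea. The gap inequality and the symmetries pass to the limit, which proves (Gap).

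We realize the GNS representation of $\omega_\lambda$ on the Fock space of free particles and holes by $O\mapsto\beta_\lambda O$. Momentum and charge are then independent of $\lambda$. By (\ref{div}), $\h_\lambda$ and $\sD_\lambda\h_\lambda$ generate the same derivation. Hence on the core $\D\Omega$
\[
H_\lambda=\sum_x\tau_xd_\lambda\,,\qquad d_\lambda=\beta_\lambda(\sD_\lambda\h_\lambda)-\omega_\lambda(\h_\lambda)\,.
\]
Here $d_\lambda$ is self-adjoint and annihilates $\Omega$. By Duhamel's formula $d_\lambda\to d_0$ in $\D$.

\medskip\noindent{\bf Step II. A relative bound.}
We claim that, for self-adjoint $V\in\D_0$ with $V\Omega=0$,
\begin{equation}\label{rel}
\pm\sum_x\tau_xV\le C\,\|V\|_{d+2}\,H_0
\end{equation}
as forms on $\D\Omega$. We combine a doubling as in \cite{H} with the telescoping argument used in stability proofs such as \cite{MZ}.

Add a second copy of the orbitals. Let $\Omega'$ be the product state in which the first copy is empty and the second is full. The exponentially decaying one-body operator $\frac\pi2P_-\otimes\sigma_2$ generates a flow $\iota$ which rotates $\Ran P_-$ into the second copy. The state $\omega_0$ is then represented by $O\mapsto\iota O$ with cyclic vector $\Omega'$. The number $N'$ of particles in the first copy plus holes in the second restricts to the number of free excitations, so $\min(e_+,e_-)N'\le H_0$. Also $\|\iota V\|_{d+2}\le C\|V\|_{d+2}$.

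Compress $\iota V$ to the states which agree with $\Omega'$ outside the cube of radius $r$, and regard the result $V_r$ as an operator on that cube. Put $V_{-1}=0$. Then $V_r\Omega'=0$ and $\|\iota V-V_r\|\le2\|\iota V-\mathbb E_r\iota V\|$. The self-adjoint operator $V_r-V_{r-1}$ annihilates the reference configuration of the cube. It is therefore bounded above and below by $\pm\|V_r-V_{r-1}\|$ times the part of $N'$ in the cube. Summing over translates and over $r$ gives (\ref{rel}).

\medskip\noindent{\bf Step III. The band.}
By (\ref{rel}) with $V=d_\lambda-d_0$ we have $\pm(H_\lambda-H_0)\le o(1)H_0$. So $H_\lambda\to H_0$ in the norm resolvent sense. By the Stone--Weierstrass theorem, $F(H_\lambda,P)\to F(H_0,P)$ in norm for all continuous $F$ vanishing at infinity.

At $\lambda=0$ the spectrum in charge one consists of the positive bands and of a part above $2e_++e_-$. The given group is thus isolated. A compact shell around it that is free of spectrum at $\lambda=0$ stays free of spectrum for small $\lambda$. The enclosed part $\Sr$ has a projector $\Pb^\lambda$ which converges in norm to $\Pb^0$.

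The maps $W_\lambda f=\sum_{x,i}f_i(x)\,\tau_x\beta_\lambda(a^*_{0,i})\Omega$ converge in norm to $W_0$ by Lemma~\ref{Aloc}, and $\Pb^0W_0W_0^*\Pb^0=\Pb^0$. Hence (\ref{res}) holds with $Z=1-o(1)$. Finally $G=W_\lambda^*\Pb^\lambda W_\lambda$ converges to the Bloch projector, and so does $p$.
\end{proof}

\section{Conclusions}\label{S7}

Two spectral properties of the unperturbed crystal, a gap and an isolated quasi-particle band of positive weight, suffice for the reduction to one particle to all orders in $\eps$. Up to errors $\Or(\eps^2)$ the interaction leaves the form of the semiclassical model unchanged. It enters only through the dispersion relation and through the first derivatives of the charge and current form factors at zero momentum transfer.

Our assumptions exclude three situations of physical interest. The interaction has finite range, so the unscreened Coulomb force is not covered. Theorem~\ref{Tdyn} concerns a fixed number of quasi-particles and does not describe their collisions, which would be needed for a Boltzmann equation at positive doping. Finally, in a metal there is no gap, and none of our constructions applies.

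\appendix
\section{Calculus of almost local operators}

We use two published locality results. First, let $\Phi_x(s)\in\D_0$ be self-adjoint and continuous in $s$, and bounded in $\D$ uniformly in $x$ and $s$. Then $\sum_x[\tau_x\Phi_x(s),\cdot\,]$ generates a unique cocycle of automorphisms $\beta_{s,s'}$, and
\begin{equation}\label{coc}
\|\beta_{s,s'}O\|_m\le b_m(|s-s'|)\,\|O\|_m\,.
\end{equation}
The function $b_m$ grows at most polynomially and depends only on the uniform bounds on $\Phi$. This is the lemma on cocycles in \cite[Section~2]{BTW}, applied to the interaction obtained by expanding $\Phi_x$ in the telescoping sum of the $\mathbb E_r\Phi_x$.

Second, let $O$ be supported in a cube of side $\ell$. The Lieb--Robinson bound for finite-range fermion systems \cite{NSY} shows that $\alpha_{s,t}O$ can be approximated within distance $r\ge C(\ell+|t-s|/\eps)$ of this cube with error $C\|O\|e^{-r/C}$. Summing the commutators of this operator with the translates of a field $R\in\Sy_0$, we get
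\begin{equation}\label{LR}
\|L_R\,\alpha_{s,t}O\|\le C_R\,\|O\|\,(\ell+|t-s|/\eps)^{d+1}\,.
\end{equation}

\begin{lemma}\label{Aloc}
For $O,O'\in\Sy$ of definite parity, the graded commutator $[T_yO,O']_\pm$ decreases rapidly in $y$ in every seminorm of $\Sy$, with bounds given by seminorms of $O$ and $O'$. The maps $L_G$, $X_l$ and $\gamma_\chi^{\pm1}$ are continuous on $\Sy$. For odd $O$ one has $\|O(f)\|\le C_O\|f\|$, where $C_O$ is a continuous seminorm.
\end{lemma}

\begin{proof}
Approximating both operators in cubes of radius less than $|y|_\infty/2$ shows that the operator norm of the graded commutator decreases rapidly. Its $\|\cdot\|_{2m}$-norm grows at most polynomially, and $\|\cdot\|_m\le C\|\cdot\|^{1/2}\|\cdot\|_{2m}^{1/2}$. Derivatives with respect to $(t,q,\eps)$ produce only powers of $y$. This proves the first claim, and with it the continuity of $L_G$ and $X_l$.

The automorphism $\gamma_\chi$ is isometric for each $\|\cdot\|_m$. Its derivatives involve the derivations $\sum_x\partial^\alpha\chi(x)[\n_x,\cdot\,]$, whose coefficients are polynomially bounded in $x$. Finally $\|O(f)\|^2\le\|\{O(f)^*,O(f)\}\|$, and Schur's test applies.
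\end{proof}

\begin{lemma}\label{Aflow}
A flow $\beta$ and its inverse are continuous automorphisms of $\Sy$ which commute with $T_y$ and preserve the charge. Moreover
\[
\beta L_{G'}\beta^{-1}=L_{\beta G'}\,,\qquad\beta\,\partial_t\,\beta^{-1}=\partial_t-iL_Y\,,\qquad Y=\int_0^1\beta_s\big(\partial_tG(s)\big)\,ds\,.
\]
If the generator $G$ is $\Or(\eps^n)$, then so are $Y$ and $\beta O-O$.
\end{lemma}

\begin{proof}
For each $\theta=(t,q,\eps)$ the flow exists and obeys (\ref{coc}) uniformly in $\theta$. Duhamel's formula reads
\[
\beta^\theta O-\beta^{\theta'}O=i\int_0^1\beta^\theta_{0,s}\big(L^\theta_{G(s)}-L^{\theta'}_{G(s)}\big)\beta^{\theta'}_{s,1}O\,ds\,.
\]
By Lemma~\ref{Aloc} all $\theta$-derivatives of $L^\theta_{G(s)}$ are equicontinuous on $\D$. Iterating the formula shows that $\beta$ is smooth in $\theta$ with bounded derivatives, and the same holds for $\beta^{-1}$. The symmetries are inherited from the generator, and they imply the first identity. The second is Duhamel's formula for $\partial_t$ combined with the first. The last claim follows from $\beta O-O=i\int_0^1\beta_sL_{G(s)}O\,ds$ and the formula for $Y$.
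\end{proof}

\begin{lemma}\label{Afc}
Every $F\in C^\infty_{\rm b}(\R\times\T^d)$ defines a continuous, charge preserving map $F(L_0,P)$ on $\D$ which commutes with $L_0$ and $\tau_y$. It is multiplicative in $F$ and satisfies
\[
(F(L_0,P)O)\,\Omega=F(H,P)\,O\Omega\,,\qquad(F(L_0,P)O)^*=\overline F(-L_0,-P)\,O^*\,.
\]
\end{lemma}

\begin{proof}
All derivatives of $F/(\lambda+i)$ are square integrable. So this function can be written as $\sum_y\int ds\,\check F(s,y)e^{is\lambda-iy\cdot k}$, where $\check F$ is integrable against every polynomial weight. Set
\[
F(L_0,P)O=(L_0+i)\sum_y\int ds\,\check F(s,y)\,e^{isL_0}\tau_yO\,.
\]
This converges in $\D$ by (\ref{coc}). The stated properties follow from the convolution theorem and the spectral theorem.
\end{proof}

The next lemma is a form of the clustering theorem for gapped systems \cite{HK}.

\begin{lemma}\label{Acl}
Let $\varpi=\omega\circ\beta$ for a flow $\beta$. There is a continuous, charge preserving map $O\mapsto O^-$ on $\Sy$, commuting with $T_y$, such that for fields of equal parity
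\[
\varpi(OO')-\varpi(O)\varpi(O')=\varpi([O^-,O']_\pm)\,.
\]
If $O_1,O_2,O_3$ have definite parity and zero expectation, then $\varpi((T_yO_1)O_2)$ and $\varpi((T_yO_1)(T_xO_2)O_3)$ decrease rapidly in $y$, respectively in $(x,y)$, with values in $\mathcal R$.
\end{lemma}

\begin{proof}
Take a smooth real $\xi$ equal to $1$ on $(-\infty,-\Delta]$ and to $0$ on $[-\Delta/2,\infty)$, and put $O^-=\beta^{-1}\xi(L_0)\beta O$. By (Gap), $\xi(L_0)O$ annihilates $\Omega$, while its adjoint maps $\Omega$ to $(O^*-\omega(O^*))\Omega$. This gives the identity. The two-point bound then follows from Lemma~\ref{Aloc}.

Among three points of diameter $R$, one has distance at least $R/2$ from both others. Move the corresponding operator to the left and apply the identity. Every resulting term contains a graded commutator of two operators at distance at least $R/2$, so Lemma~\ref{Aloc} applies again.
\end{proof}

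The last lemma is a variant of the parallel transport condition of \cite{MO,BTW}.

\begin{lemma}\label{Ader}
If $\delta$ is a continuous derivation of $\D$ and $O\in\D$ is diagonal, then $\omega(\delta O)=0$.
\end{lemma}

\begin{proof}
Let $G_r=\int\delta(u)u^*\,du$, the integral being over the unitary group of $\mathfrak A_r$. By invariance of the Haar measure, $\delta=[G_r,\cdot\,]$ on $\mathfrak A_r$. By continuity of $\delta$, $\|G_r\|$ grows at most polynomially in $r$. Hence $\omega(\delta\,\mathbb E_rO)=\omega([G_r,\mathbb E_rO-O])\to0$, while $\mathbb E_rO\to O$ in $\D$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BCFFS} V.~Bach, T.~Chen, J.~Faupin, J.~Fr\"ohlich, I.~M.~Sigal, \emph{Effective dynamics of an electron coupled to an external potential in non-relativistic QED}, Ann.\ Henri Poincar\'e 14 (2013), arXiv:1202.3189.

\bibitem{BBDF} S.~Bachmann, A.~Bols, W.~De Roeck, M.~Fraas, \emph{A many-body index for quantum charge transport}, Commun.\ Math.\ Phys.\ 375 (2020).

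\bibitem{BDF} S.~Bachmann, W.~De Roeck, M.~Fraas, \emph{The adiabatic theorem and linear response theory for extended quantum systems}, Commun.\ Math.\ Phys.\ 361 (2018), arXiv:1705.02838.

\bibitem{BDN} S.~Bachmann, W.~Dybalski, P.~Naaijkens, \emph{Lieb--Robinson bounds, Arveson spectrum and Haag--Ruelle scattering theory for gapped quantum spin systems}, Ann.\ Henri Poincar\'e 17 (2016).

\bibitem{BMNS} S.~Bachmann, S.~Michalakis, B.~Nachtergaele, R.~Sims, \emph{Automorphic equivalence within gapped phases of quantum lattice systems}, Commun.\ Math.\ Phys.\ 309 (2012).

\bibitem{BTW} L.~Becker, S.~Teufel, M.~Wesle, \emph{Automorphic equivalence within gapped phases of infinitely extended fermion systems}, arXiv:2507.13321.

\bibitem{CS} J.-Y.~Chen, D.~T.~Son, \emph{Berry Fermi liquid theory}, Ann.\ Phys.\ 377 (2017), arXiv:1604.07857.

\bibitem{Co} A.~Connes, \emph{Noncommutative Geometry}, Academic Press, 1994.

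\bibitem{DS} W.~De Roeck, M.~Salmhofer, \emph{Persistence of exponential decay and spectral gaps for interacting fermions}, Commun.\ Math.\ Phys.\ 365 (2019), arXiv:1712.00977.

\bibitem{FT} S.~Freund, S.~Teufel, \emph{Peierls substitution for magnetic Bloch bands}, Anal.\ PDE 9 (2016).

\bibitem{Hae} J.~Haegeman, S.~Michalakis, B.~Nachtergaele, T.~J.~Osborne, N.~Schuch, F.~Verstraete, \emph{Elementary excitations in gapped quantum spin systems}, Phys.\ Rev.\ Lett.\ 111 (2013), 080401.

\bibitem{H} M.~B.~Hastings, \emph{The stability of free Fermi Hamiltonians}, J.\ Math.\ Phys.\ 60 (2019), 042201.

\bibitem{HK} M.~B.~Hastings, T.~Koma, \emph{Spectral gap and exponential decay of correlations}, Commun.\ Math.\ Phys.\ 265 (2006).

\bibitem{HW} M.~B.~Hastings, X.-G.~Wen, \emph{Quasiadiabatic continuation of quantum states}, Phys.\ Rev.\ B 72 (2005), 045141.

\bibitem{HT} J.~Henheik, S.~Teufel, \emph{Adiabatic theorem in the thermodynamic limit: systems with a gap in the bulk}, Forum Math.\ Sigma 10 (2022), arXiv:2012.15239.

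\bibitem{KS} A.~Kapustin, N.~Sopenko, \emph{Local Noether theorem for quantum lattice systems and topological invariants of gapped states}, J.\ Math.\ Phys.\ 63 (2022), 091903.

\bibitem{Kohn} W.~Kohn, \emph{Effective mass theory in solids from a many-particle standpoint}, Phys.\ Rev.\ 105 (1957), 509.

\bibitem{Ku} P.~Kuchment, \emph{Tight frames of exponentially decaying Wannier functions}, J.\ Phys.\ A 42 (2009), 025203.

\bibitem{MZ} S.~Michalakis, J.~P.~Zwolak, \emph{Stability of frustration-free Hamiltonians}, Commun.\ Math.\ Phys.\ 322 (2013).

\bibitem{MT} D.~Monaco, S.~Teufel, \emph{Adiabatic currents for interacting fermions on a lattice}, Rev.\ Math.\ Phys.\ 31 (2019).

\bibitem{MO} A.~Moon, Y.~Ogata, \emph{Automorphic equivalence within gapped phases in the bulk}, J.\ Funct.\ Anal.\ 278 (2020).

\bibitem{NSY} B.~Nachtergaele, R.~Sims, A.~Young, \emph{Lieb--Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems}, Contemp.\ Math.\ 717 (2018).

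\bibitem{NS} G.~Nenciu, V.~Sordoni, \emph{Semiclassical limit for multistate Klein--Gordon systems: almost invariant subspaces, and scattering theory}, J.\ Math.\ Phys.\ 45 (2004).

\bibitem{PST} G.~Panati, H.~Spohn, S.~Teufel, \emph{Space-adiabatic perturbation theory}, Adv.\ Theor.\ Math.\ Phys.\ 7 (2003), 145--204.

\bibitem{PST2} G.~Panati, H.~Spohn, S.~Teufel, \emph{Effective dynamics for Bloch electrons: Peierls substitution and beyond}, Commun.\ Math.\ Phys.\ 242 (2003), arXiv:math-ph/0212041.

\bibitem{SB} R.~Shindou, L.~Balents, \emph{Artificial electric field in Fermi liquids}, Phys.\ Rev.\ Lett.\ 97 (2006), 216601.

\bibitem{ST} H.-M.~Stiepan, S.~Teufel, \emph{Semiclassical approximations for Hamiltonians with operator-valued symbols}, Commun.\ Math.\ Phys.\ 320 (2013).

\bibitem{SN} G.~Sundaram, Q.~Niu, \emph{Wave-packet dynamics in slowly perturbed crystals: gradient corrections and Berry-phase effects}, Phys.\ Rev.\ B 59 (1999), 14915.

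\bibitem{T} S.~Teufel, \emph{Non-equilibrium almost-stationary states and linear response for gapped quantum systems}, Commun.\ Math.\ Phys.\ 373 (2020), arXiv:1708.03581.

\bibitem{TS} S.~Teufel, H.~Spohn, \emph{Semiclassical motion of dressed electrons}, Rev.\ Math.\ Phys.\ 14 (2002), arXiv:math-ph/0010009.

\bibitem{Y} D.~A.~Yarotsky, \emph{Quasi-particles in weak perturbations of non-interacting quantum lattice systems}, arXiv:math-ph/0411042.

\end{thebibliography}

\end{document}
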